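# On the convergence of the matrix regularization of the area functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the large $N$ limit of the Yang–Mills matrix action, which replaces the area in the matrix regularization of membranes. We show that every sequence of Hermitian matrices with bounded rescaled action generates, up to a subsequence, a closed surface with integer multiplicity, and that the action $\Gamma$-converges to the square of the area. No bound on operator norms and no semiclassical structure is assumed. As a consequence, in every homology class of the square flat torus of any dimension, exact solutions of the unitary matrix equations subconverge to an area minimizing surface.

**Contents.** 1 Introduction · 2 Matrix scheme · 3 Stability · 4 Consistency · 5 Convergence of the matrix scheme · 6 Conclusions

## 1 Introduction

Let $\Sigma$ be a closed oriented surface with an area form $\Omega$ of total mass one. The Schild action [25] of a map $\varphi:\Sigma\to\mathbb R^d$ is

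$$\int_\Sigma\sum_{j<k}\{\varphi_j,\varphi_k\}^2\,\Omega,\qquad d\varphi_j\wedge d\varphi_k=\{\varphi_j,\varphi_k\}\,\Omega. \tag{1.1}$$

Its infimum over $\Omega$ is the square of the area of $\varphi$. The regularization of Goldstone and Hoppe [16] replaces the functions $\varphi_j$ by Hermitian $N\times N$ matrices $X_j$, and the bracket by a commutator. This gives the action

$$E_N(X)=4\pi^2N\sum_{j<k}\|[X_j,X_k]\|_2^2, \tag{1.2}$$

where $\|A\|_2^2=\operatorname{Tr}A^*A$. For surfaces in the torus $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ one uses unitary matrices $U_j$ and

$$E_N(U)=4\pi^2N\sum_{j<k}\|W_{jk}-I\|_2^2,\qquad W_{jk}=U_jU_kU_j^*U_k^*. \tag{1.3}$$

The critical points of (1.3) solve

$$\sum_{k\ne j}\Big(W_{jk}-W_{jk}^*-U_k^*(W_{jk}-W_{jk}^*)U_k\Big)=0,\qquad j=1,\dots,d. \tag{1.4}$$

Up to normalization, (1.2) is the bosonic potential of the matrix models [5, 17], and (1.3) is the Eguchi–Kawai action [11]. Their interpretation as an area is rigorous in one direction. Berezin–Toeplitz quantization turns a given smooth surface into matrices along which (1.2) tends to (1.1), see [7, 23].

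Much less is known in the opposite direction. Surfaces have been attached to matrices by means of a Dirac matrix [6] or of coherent states [18]. Integer invariants are available for matrices that satisfy the relations of a fixed sphere or torus up to a small error in the operator norm [12, 14]. These constructions do not identify the limit of a sequence of which only the action is controlled. Arnlind, Hoppe and Kontsevich [4] studied the critical points of such actions, in Euclidean spaces and in tori, as *quantum minimal surfaces*; see also [3]. To our knowledge, solutions have been constructed only for special surfaces, and the general correspondence with minimal surfaces has remained formal.

Our aim is to identify the variational limit of (1.2) and (1.3). We prove that a bound on $E_N$ alone forces the matrices to generate an integral cycle $T$ (Theorem 5.1), and that $E_N$ $\Gamma$-converges to the squared mass of $T$ (Theorem 5.2). We then obtain solutions of (1.4) converging to area minimizing surfaces in every homology class of $\mathbb T^d$ (Theorem 5.4). We also obtain the sharp asymptotic isoperimetric inequality for bounded triples of matrices (Theorem 5.6).

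The main difficulty is the integrality of $T$. The action vanishes on all commuting tuples, so the eigenvalues may fill an open set and no spectral gap is available. The current we use is the membrane current of Kabat and Taylor [21]. It is a relative of the trace form of Helton and Howe [15], whose density need not be integer valued in infinite dimensions [8]. The size $N$ therefore has to enter the argument. We compute an index at the scale $N^{-3/8}$, where a typical ball contains no eigenvalue while the commutators are still small. We then transport this information to scales independent of $N$.

The trace formula for the index is of the type used in [14]. The overall plan, with a quantized degree, slicing and polyhedral approximation, is modelled on the Ginzburg–Landau theory of Jerrard and Soner [20] and of Alberti, Baldo and Orlandi [1].

Section 2 contains the notation and the results we quote. In Section 3 we derive the estimates that follow from the action bound. Section 4 shows that the winding numbers of the matrix current are almost integers. The main theorems are stated and proved in Section 5.

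## 2 Matrix scheme

### 2.1 Functional calculus

**Matrices.** We write $\|A\|$ for the operator norm. The trace is not normalized. For a $d$-tuple $X$ of Hermitian $N\times N$ matrices and $a,b\in\mathbb R^d$ we set

$$F_{jk}=-i[X_j,X_k],\qquad F(a,b)=-i[a\cdot X,b\cdot X],\qquad e(a)=e^{ia\cdot X},$$

$$\delta=\delta(X)=\Big(\sum_{j<k}\|F_{jk}\|_2^2\Big)^{1/2},\qquad \|X\|=\max_{|a|=1}\|a\cdot X\|.$$

Thus $E_N=4\pi^2N\delta^2$ and $\|F(a,b)\|_2\le\delta\,|a\wedge b|$. The notation $A\lesssim B$ means $A\le CB$, with $C$ independent of $N$ and of the scales $\eta,\lambda,r$ introduced below.

**Weyl calculus.** For $f(x)=\int\hat f(a)e^{ia\cdot x}\,da$ we define, following [2],

$$f(X)=\int\hat f(a)e(a)\,da,\qquad [f]_m=\int|a|^m|\hat f|\,da,\qquad \langle f\rangle_m=\Big(\int|a|^{2m}|\hat f|^2\,da\Big)^{1/2}.$$

Here $f$ is a Schwartz function. In the first two formulae we also allow an additive constant, for which $\hat f$ is a Dirac mass. We have $\|f(X)\|\le[f]_0$, and $f(X)$ is Hermitian for real $f$. The function $f^\lambda(x)=f(x/\lambda)$ satisfies

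$$[f^\lambda]_m=\lambda^{-m}[f]_m,\qquad \langle f^\lambda\rangle_m=\lambda^{d/2-m}\langle f\rangle_m. \tag{2.1}$$

**Locality.** For complex $a$ we have $\|e(a)\|\le\exp(\|X\|\,|\operatorname{Im}a|)$. By the Paley–Wiener–Schwartz theorem, the distribution $f\mapsto f(X)$ is supported in the closed ball of radius $\|X\|$. Hence $f(X)$ is defined for every smooth $f$. For a monomial it is the symmetrized product of the matrices.

If $\|X\|\le R$, we may multiply $f$ by a fixed cut-off function without changing $f(X)$. This gives

$$\|f(X)\|\le C_R\|f\|_{C^{d+1}(B_{R+1})}. \tag{2.2}$$

**Definition 2.1 (Matrix current).** For a function $f$ and a form $\omega=\sum_{j<k}\omega_{jk}\,dx_j\wedge dx_k$ we set

$$\mu_X(f)=\frac1N\operatorname{Tr}f(X),\qquad T_X(\omega)=2\pi\sum_{j<k}\operatorname{Tr}\big(\omega_{jk}(X)F_{jk}\big).$$

A sequence $X^N$ *generates* $(\mu,T)$ if $\mu_{X^N}\to\mu$ and $T_{X^N}\to T$ in the sense of distributions.

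**Unitary matrices.** We regard $\mathbb T^d$ as the set $\{z\in\mathbb C^d:z_j=e^{i\theta_j}\}\subset\mathbb R^{2d}$. A unitary $d$-tuple $U$ is identified with the Hermitian $2d$-tuple $X$ of its real and imaginary parts. Then $\|X\|\le\sqrt d$.

The real and imaginary parts of each $U_j$ commute. Moreover, the four commutators of $U_j$ or $U_j^*$ with $U_k$ or $U_k^*$ all have norm $\|W_{jk}-I\|_2$. It follows that $E_N(X)=E_N(U)$, so (1.3) is a restriction of (1.2).

### 2.2 Currents and quantization

An *integral cycle* is an integer rectifiable 2-current $T$ with $\partial T=0$ and finite mass $\mathbf M(T)$. Its area measure is denoted by $|T|$. We shall use three known results.

**Proposition 2.2 (Slices; [13, 4.3.2], [19, 26]).** *Let $T$ be a real 2-current in $\mathbb R^d$ with finite mass and $\partial T=0$. For an orthogonal projection $P:\mathbb R^d\to\mathbb R^2$ there are finite signed measures $\nu_y$, with total variation integrable in $y\in\mathbb R^2$, such that*

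$$T\big(u\,P^*(\phi\,dy_1\wedge dy_2)\big)=\int\phi(y)\,\nu_y(u)\,dy$$

*for all test functions $u,\phi$. If, for every $P$ and almost every $y$, the measure $\nu_y$ is a finite sum of Dirac masses with integer coefficients, then $T$ is an integral cycle.*

The statement reduces to compact supports by restricting $T$ to balls of generic radius.

**Proposition 2.3 (Polyhedral approximation; [13, 4.2.20]).** *Let $S$ be an integral 2-current with compact support and let $\varepsilon>0$. There are an integral polyhedral chain $\Pi$, supported within $\varepsilon$ of $\operatorname{spt}S$, and a $C^1$ diffeomorphism $\Psi$ such that $|\Psi-\mathrm{id}|\le\varepsilon$, both $\Psi$ and $\Psi^{-1}$ are $(1+\varepsilon)$-Lipschitz, and*

$$\mathbf M(\Pi-\Psi_\#S)+\mathbf M(\partial\Pi-\partial\Psi_\#S)\le\varepsilon.$$

**Proposition 2.4 (Berezin–Toeplitz quantization; [7], [23, Chapter 7]).** *Let $(\Sigma,\Omega)$ be as in (1.1). For all large $N$ there are linear maps $Q_N$ from $C^\infty(\Sigma;\mathbb C)$ to the $N\times N$ matrices such that*

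$$Q_N(1)=I,\quad Q_N(\bar f)=Q_N(f)^*,\quad \|Q_N(f)\|\le\sup|f|,\quad \frac1N\operatorname{Tr}Q_N(f)\to\int_\Sigma f\,\Omega,$$

*and, in the operator norm,*

$$Q_N(f)Q_N(g)=Q_N(fg)+N^{-1}Q_N(C(f,g))+O(N^{-2}). \tag{2.3}$$

*Here $C$ is a bidifferential operator with $C(f,g)-C(g,f)=\frac{i}{2\pi}\{f,g\}$.*

For connected $\Sigma$ one uses the powers of a line bundle of degree one with Chern form $\Omega$. Their spaces of holomorphic sections realize every large dimension. The sign of the bracket can be reversed by transposing all matrices. For disconnected $\Sigma$ one takes a direct sum, with a block of size $N\Omega(\Sigma')+O(1)$ for each component $\Sigma'$.

## 3 Stability

### 3.1 Product rule and chain rule

**Lemma 3.1.** *For all vectors in $\mathbb R^d$,*

$$\|e(a_1)\cdots e(a_m)-e(a_1+\dots+a_m)\|_2\le\frac\delta2\sum_{p<q}|a_p\wedge a_q|, \tag{3.1}$$

$$\Big|\operatorname{Tr}\big(e(a)[e(b),e(c)]\big)+i\operatorname{Tr}\big(e(a+b+c)F(b,c)\big)\Big|\le\frac{\delta^2}2|b||c|\big(|b||c|+|a||b|+|a||c|\big). \tag{3.2}$$

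*Proof.* We use Duhamel's formula

$$[e^{iA},Z]=i\int_0^1e^{isA}[A,Z]e^{i(1-s)A}\,ds.$$

The derivative of $s\mapsto e(sa)e(sb)e(-s(a+b))$ is $i\,e(sa)[a\cdot X,e(sb)]\,e(-s(a+b))$. Its Hilbert–Schmidt norm is at most $s\delta|a\wedge b|$. This proves (3.1) for $m=2$, and the general case follows by induction.

Two applications of Duhamel's formula and the cyclicity of the trace give

$$\operatorname{Tr}\big(e(a)[e(b),e(c)]\big)=-i\int_0^1\!\!\int_0^1\operatorname{Tr}\Big(F(b,c)\,e((1-t)c)\,e((1-s)b)\,e(a)\,e(sb)\,e(tc)\Big)ds\,dt.$$

By (3.1), the product of the five exponentials differs from $e(a+b+c)$ by at most $\frac\delta2(|b\wedge c|+|a\wedge b|+|a\wedge c|)$ in the Hilbert–Schmidt norm. The Cauchy–Schwarz inequality yields (3.2). ∎

Definition 2.1 gives

$$T_X(f\,dg\wedge dh)=-2\pi\iiint\hat f(a)\hat g(b)\hat h(c)\operatorname{Tr}\big(e(a+b+c)F(b,c)\big)\,da\,db\,dc.$$

Integrating Lemma 3.1 against the Fourier transforms, we obtain the following rules.

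**Lemma 3.2.** *Set $\mathcal R(f,g,h)=-2\pi i\operatorname{Tr}\big(f(X)[g(X),h(X)]\big)-T_X(f\,dg\wedge dh)$. Then*

$$\|f(X)g(X)-(fg)(X)\|_2\le\tfrac12\delta\,[f]_1[g]_1, \tag{3.3}$$

$$|\mathcal R(f,g,h)|\le\pi\delta^2\big([f]_0[g]_2[h]_2+[f]_1[g]_2[h]_1+[f]_1[g]_1[h]_2\big). \tag{3.4}$$

### 3.2 First a priori estimates

The matrix current is an exact cycle:

$$T_X(d\gamma)=0\quad\text{for every smooth 1-form }\gamma. \tag{3.5}$$

Indeed, by locality it suffices to consider $\gamma=f\,dx_k$ with $f\in C_c^\infty$. In this case

$$T_X(d\gamma)=2\pi\int\hat f(a)\operatorname{Tr}\big(e(a)[a\cdot X,X_k]\big)\,da.$$

The trace vanishes because $e(a)$ commutes with $a\cdot X$.

Next, for a real test form $\omega$, the Cauchy–Schwarz inequality gives

$$|T_X(\omega)|^2\le E_N(X)\sum_{j<k}\frac1N\operatorname{Tr}\big(\omega_{jk}(X)^2\big). \tag{3.6}$$

Combining this with (3.3) and $|\operatorname{Tr}A|\le\sqrt N\|A\|_2$, we get

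$$|T_X(\omega)|^2\le E_N(X)\Big(\mu_X(|\omega|^2)+C_\omega\,\delta N^{-1/2}\Big). \tag{3.7}$$

We also have

$$|\mu_X(f)|\le[f]_0,\qquad |T_X(\omega)|^2\le E_N(X)\sum_{j<k}[\omega_{jk}]_0^2. \tag{3.8}$$

Fix a sequence $\omega_l$ that is dense among real test forms in the norm $[\,\cdot\,]_0$, and put

$$\mathsf d(S,T)=\sum_l2^{-l}\min\{1,|S(\omega_l)-T(\omega_l)|\}.$$

By (3.8), $\mathsf d$ metrizes the convergence of matrix currents of bounded action and of currents of bounded mass.

If $\|X^N\|$ and $E_N(X^N)$ are both bounded, then (2.2) and (3.6) show that convergence of the currents may be tested on polynomial forms. It then holds for all smooth forms.

### 3.3 Index inequality

**Lemma 3.3.** *For any three Hermitian matrices $n_1,n_2,n_3$ of the same size,*

$$\operatorname{dist}\Big(-\tfrac{3i}2\operatorname{Tr}\big(n_1[n_2,n_3]\big),\,\mathbb Z\Big)\le\Big\|\sum_jn_j^2-I\Big\|_2^2+\sum_{j<k}\|[n_j,n_k]\|_2^2. \tag{3.9}$$

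*Proof.* Let $D=\sum_j\sigma_j\otimes n_j$, where $\sigma_j$ are the Pauli matrices. Then

$$\operatorname{Tr}D=0,\qquad \operatorname{Tr}D^3=6i\operatorname{Tr}\big(n_1[n_2,n_3]\big),\qquad D^2=1\otimes\sum_jn_j^2+\sum_{j<k}\sigma_j\sigma_k\otimes[n_j,n_k].$$

Hence the right-hand side of (3.9) equals $\frac12\|D^2-I\|_2^2$.

For $t\ge0$ we have $1-\frac12(3t-t^3)=\frac12(t-1)^2(t+2)$. Therefore, with $\operatorname{sgn}0=1$,

$$\big|\tfrac12(3t-t^3)-\operatorname{sgn}t\big|\le(t^2-1)^2\quad\text{for all }t\in\mathbb R.$$

We sum over the eigenvalues of $D$. Their number is even, so the sum of their signs is an even integer. Thus $-\frac12\operatorname{Tr}D^3$ lies within $\|D^2-I\|_2^2$ of $2\mathbb Z$, which is (3.9). ∎

### 3.4 Second a priori estimates

In dimension three we need sharper estimates, which hold on average over translations. For a Hermitian triple $Y$ and $y\in\mathbb R^3$ we write $f(Y-y)$ for $f(\cdot-y)$ evaluated at $Y$.

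**Lemma 3.4.** *Let $f,g,h$ be Schwartz functions on $\mathbb R^3$, let $A$ be a matrix, and let $\delta=\delta(Y)$. Then*

$$\int\|f(Y-y)A\|_2^2\,dy=\int\|Af(Y-y)\|_2^2\,dy=\|f\|_{L^2}^2\|A\|_2^2, \tag{3.10}$$

$$\int\|f(Y-y)g(Y-y)-(fg)(Y-y)\|_2^2\,dy\lesssim\delta^2\langle f\rangle_1^2[g]_1^2. \tag{3.11}$$

*Moreover, the function $\mathcal R(y)=\mathcal R\big(f(\cdot-y),g(\cdot-y),h(\cdot-y)\big)$ satisfies*

$$\|\mathcal R\|_{L^2}\lesssim\delta^2\big([f]_0\langle g\rangle_2[h]_2+[f]_1\langle g\rangle_2[h]_1+[f]_1[g]_1\langle h\rangle_2\big). \tag{3.12}$$

*Proof.* We have $f(Y-y)=\int\hat f(a)e(a)e^{-ia\cdot y}\,da$, and $e(a)$ is unitary. Plancherel's theorem in $y$, applied entrywise, gives (3.10).

The matrix in (3.11) has a Fourier transform in $y$ whose Hilbert–Schmidt norm is bounded, by (3.1), by a multiple of $\delta\,(|\cdot||\hat f|)*(|\cdot||\hat g|)$. Plancherel's theorem and Young's inequality give (3.11).

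Similarly, (3.2) bounds the Fourier transform of $\mathcal R$ by a multiple of $\delta^2$ times the sum of three triple convolutions. In each of them we estimate one factor carrying the weight $|\cdot|^2$ in $L^2$ and the other two in $L^1$. This gives (3.12). ∎

## 4 Consistency

The winding number of a closed surface in $\mathbb R^3$ about a point is an integer. In this section we show that the matrix current has this property up to a small error.

Fix a smooth map $\psi:\mathbb R^3\to\mathbb R^3$ with $\psi(x)=x/|x|$ for $|x|\ge1$, and set

$$J=\frac3{4\pi}\det\nabla\psi,\qquad J_\lambda=\lambda^{-3}J^\lambda,\qquad \alpha_\lambda=\frac3{4\pi}\,\psi_1^\lambda\,d\psi_2^\lambda\wedge d\psi_3^\lambda.$$

The function $J$ is supported in $\overline B_1$, its integral is $1$, and $d\alpha_\lambda=J_\lambda\,dx$. The *winding number at scale $\lambda$* of a triple $Y$ is

$$G_\lambda(y)=T_Y\big(\alpha_\lambda(\cdot-y)\big).$$

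In Steps 1–3 we assume

$$\|Y\|\le R,\qquad N\delta(Y)^2\le\Lambda,\qquad y\in B_\rho, \tag{4.1}$$

and constants may depend on $R,\Lambda,\rho$. We let $\eta$ be the largest integer power of $2$ not exceeding $N^{-3/8}$. We also fix $\chi\in C_c^\infty(\mathbb R^3)$ with $\chi=1$ on $B_2$.

### 4.1 Step 1 – the symbols

Let $L\ge\max\{1,R+\rho\}$ be a fixed power of $2$ and put $f=\chi^L\psi^\eta$. For $y\in B_\rho$, the functions $f(\cdot-y)$ and $\psi^\eta(\cdot-y)$ agree on $B_{R+1}$. By locality they are interchangeable in the Weyl calculus of $Y$.

Writing $L=2^K\eta$, we have

$$f=(\chi\psi)^\eta+\sum_{k=1}^Kq^{2^k\eta},\qquad q(x)=\frac x{|x|}\big(\chi(x)-\chi(2x)\big)\in C_c^\infty.$$

Summing (2.1) over these pieces gives, for each component,

$$[f_j]_0\lesssim\log N,\quad [f_j]_1\lesssim\eta^{-1},\quad [f_j]_2\lesssim\eta^{-2},\quad \langle f_j\rangle_1\lesssim1,\quad \langle f_j\rangle_2\lesssim\eta^{-1/2}. \tag{4.2}$$

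### 4.2 Step 2 – the microscopic winding number

We apply Lemma 3.3 to $n_j(y)=f_j(Y-y)$. The function $w=1-|\psi|^2$ belongs to $C_c^\infty$, and locality gives

$$\sum_jn_j^2-I=-w^\eta(Y-y)+\sum_j\Big(f_j(Y-y)^2-(f_j^2)(Y-y)\Big).$$

By (3.10) with $A=I$,

$$\int\|w^\eta(Y-y)\|_2^2\,dy=N\eta^3\|w\|_{L^2}^2.$$

The remaining terms, and the commutators $[n_j,n_k]$, are estimated by (3.11) and (4.2). Thus the integral over $B_\rho$ of the right-hand side of (3.9) is

$$\lesssim N\eta^3+\delta^2\eta^{-2}\lesssim N^{-1/8}.$$

On the other hand,

$$-\tfrac{3i}2\operatorname{Tr}\big(n_1[n_2,n_3]\big)=G_\eta(y)+\tfrac3{4\pi}\mathcal R(y),$$

where $\mathcal R(y)$ is formed with $f_1,f_2,f_3$. By (3.12) and (4.2),

$$\|\mathcal R\|_{L^2}\lesssim\delta^2\eta^{-5/2}\log N\lesssim N^{-1/16}\log N.$$

Consequently,

$$\int_{B_\rho}\operatorname{dist}(G_\eta,\mathbb Z)\,dy\lesssim N^{-1/16}\log N. \tag{4.3}$$

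### 4.3 Step 3 – change of scale

Since $\partial_sJ_s=-\operatorname{div}\big(s^{-4}xJ(x/s)\big)$, we have

$$J_1-J_2=\operatorname{div}\kappa,\qquad \kappa(x)=\int_1^2s^{-4}xJ(x/s)\,ds.$$

The field $\kappa$ is smooth and supported in $\overline B_2$, so $\chi\kappa=\kappa$. Put

$$\beta_\lambda=\lambda^{-2}\big(\kappa_1^\lambda\,dx_2\wedge dx_3+\kappa_2^\lambda\,dx_3\wedge dx_1+\kappa_3^\lambda\,dx_1\wedge dx_2\big).$$

The form $\alpha_\lambda-\alpha_{2\lambda}-\beta_\lambda$ is closed on $\mathbb R^3$ and hence exact. By (3.5),

$$G_\lambda(y)-G_{2\lambda}(y)=T_Y\big(\beta_\lambda(\cdot-y)\big). \tag{4.4}$$

The right-hand side is a sum of three terms $2\pi\lambda^{-2}\operatorname{Tr}\big(\kappa_l^\lambda(Y-y)F\big)$, where $F$ is one of the matrices $F_{jk}$ of $Y$. We factor $F=AB$ with $A=\operatorname{sgn}(F)|F|^{1/2}$ and $B=|F|^{1/2}$. Then

$$\|A\|_2\|B\|_2\le\operatorname{Tr}|F|\le\sqrt N\,\delta\lesssim1.$$

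Next we split

$$\operatorname{Tr}\big(\kappa_l^\lambda(Y-y)F\big)=\operatorname{Tr}\big(\kappa_l^\lambda(Y-y)A\,B\chi^\lambda(Y-y)\big)+\operatorname{Tr}\big(Z(y)F\big),$$

where

$$Z(y)=(\chi^\lambda\kappa_l^\lambda)(Y-y)-\chi^\lambda(Y-y)\,\kappa_l^\lambda(Y-y).$$

By the Cauchy–Schwarz inequality and (3.10), the $L^1$ norm of the first term is at most

$$\|\kappa_l^\lambda\|_{L^2}\|\chi^\lambda\|_{L^2}\|A\|_2\|B\|_2\lesssim\lambda^3.$$

By (3.11) and (2.1), the $L^2$ norm of the second term is $\lesssim\delta^2\lambda^{-1/2}$. Hence

$$\|G_\lambda-G_{2\lambda}\|_{L^1(B_\rho)}\lesssim\lambda+\delta^2\lambda^{-5/2}.$$

Summing over the dyadic scales between $\eta$ and a dyadic number $r\ge\eta$, we obtain

$$\|G_\eta-G_r\|_{L^1(B_\rho)}\lesssim r+N^{-1/16}. \tag{4.5}$$

### 4.4 Step 4 – change of variables

Now let $X$ be an arbitrary Hermitian $d$-tuple. Take $\Phi\in C_c^\infty(\mathbb R^d;\mathbb R^3)$ and put $Y_a=\Phi_a(X)$, $a=1,2,3$. Then $\|Y\|\le C_\Phi$, and (3.3) gives $\delta(Y)\le C_\Phi\delta(X)$.

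For a polynomial $p$, the matrix $p(Y)$ is a linear combination of products of the $Y_a$. Repeated use of (3.3) gives

$$\|p(Y)-(p\circ\Phi)(X)\|_2\le C_{p,\Phi}\,\delta(X).$$

We insert this in $T_Y(p\,dy_a\wedge dy_b)=-2\pi i\operatorname{Tr}\big(p(Y)[Y_a,Y_b]\big)$ and apply (3.4). For every polynomial form $\omega$ this yields

$$|T_Y(\omega)-T_X(\Phi^*\omega)|\le C_{\omega,\Phi}\,\delta(X)^2. \tag{4.6}$$

The four steps give the two statements needed below.

**Lemma 4.1 (Consistency of the winding number).** *Under (4.1), for $N\ge2$ and every dyadic $r\ge\eta$,*

$$\int_{B_\rho}\operatorname{dist}(G_r,\mathbb Z)\,dy\lesssim r+N^{-1/16}\log N.$$

**Lemma 4.2 (Consistency of the push-forward).** *Suppose that $E_N(X^N)$ is bounded and $T_{X^N}\to T$. Let $\Phi\in C_c^\infty(\mathbb R^d;\mathbb R^3)$. Then $Y^N=\Phi(X^N)$ satisfies (4.1) for some $R,\Lambda$, and $T_{Y^N}(\omega)\to T(\Phi^*\omega)$ for every smooth 2-form $\omega$.*

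Lemma 4.1 follows from (4.3) and (4.5). Lemma 4.2 follows from (4.6) and the last paragraph of Section 3.2.

## 5 Convergence of the matrix scheme

### 5.1 Convergence to an integral cycle

**Theorem 5.1 (Compactness and lower bound).** *Let $X^N$ be $d$-tuples of Hermitian $N\times N$ matrices, $N\to\infty$, with $\sup_NE_N(X^N)<\infty$. Then a subsequence generates a pair $(\mu,T)$. For every such pair:*

- *$\mu$ is a non-negative measure with $\mu(\mathbb R^d)\le1$;*
- *$T$ is an integral cycle;*
- *$T=\tau\mu$ for a field of 2-vectors $\tau\in L^2(\mu)$, and along the subsequence*

$$\mathbf M(T)^2\le\int|\tau|^2\,d\mu\le\liminf_{N\to\infty}E_N(X^N). \tag{5.1}$$

*If $T\neq0$ and $E_N(X^N)\to\mathbf M(T)^2$, then $\mu=|T|/\mathbf M(T)$.*

*Proof.* **The limit.** A convergent subsequence exists by (3.8).

Let $f\in C_c^\infty$ be real, and let $c>0$ be such that $c+f>0$. Applying (3.3) to $\sqrt{c+f}$ and passing to the limit gives $c+\mu(f)\ge0$. Hence $\mu$ is a non-negative measure of total mass at most one.

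From (3.7) we get

$$|T(\omega)|^2\le\big(\liminf E_N\big)\int|\omega|^2\,d\mu.$$

The Riesz theorem gives $T=\tau\mu$ and the second inequality in (5.1). In particular $T$ has finite mass, and $\partial T=0$ by (3.5).

**Images in $\mathbb R^3$.** Let $\Phi\in C_c^\infty(\mathbb R^d;\mathbb R^3)$. The current $\Phi_\#T$ is a compactly supported cycle of finite mass in $\mathbb R^3$. It is therefore the boundary of a compactly supported function $\Theta\in BV(\mathbb R^3)$:

$$T(\Phi^*\omega)=\int\Theta\,d\omega\quad\text{for all smooth 2-forms }\omega. \tag{5.2}$$

By Lemma 4.2, for fixed $r$ and $y$, the winding numbers of $\Phi(X^N)$ satisfy

$$G_r(y)\to\Theta_r(y):=\int\Theta(x)J_r(x-y)\,dx.$$

Lemma 4.1 and Fatou's lemma give

$$\int_{B_\rho}\operatorname{dist}(\Theta_r,\mathbb Z)\,dy\lesssim r$$

for all dyadic $r$. Since $\Theta_r\to\Theta$ in $L^1$ as $r\to0$, and $\rho$ is arbitrary, $\Theta$ is integer valued almost everywhere.

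**Slices.** Let $P$ and $\nu_y$ be as in Proposition 2.2. Take a real $h\in C_c^\infty(\mathbb R^d)$ and $\zeta\in C_c^\infty$ with $\zeta=1$ near $\operatorname{spt}h$. We use the preceding paragraph with $\Phi=(\zeta P,h)$.

Let $u$ be smooth with $u(0)=0$ and $u'\in C_c^\infty(0,\infty)$, and let $\phi\in C_c^\infty(\mathbb R^2)$. Denote the coordinates in $\mathbb R^3$ by $(y_1,y_2,z)$. Then

$$\Phi^*\big(u(z)\phi(y)\,dy_1\wedge dy_2\big)=u(h)\,P^*(\phi\,dy_1\wedge dy_2).$$

Hence (5.2) and the layer cake formula give

$$\iint\phi(y)u'(z)\,\nu_y(\{h>z\})\,dz\,dy=\iint\phi(y)u'(z)\,\Theta(y,z)\,dz\,dy.$$

It follows that $\nu_y(\{h>z\})\in\mathbb Z$ for almost all $(y,z)$ with $z>0$. By right continuity in $z$, for almost every $y$ this holds for all $z>0$.

We let $h$ run through a countable family that is uniformly dense in $C_0(\mathbb R^d)$, and we discard one null set of points $y$. Given a compact set $\mathcal C$, choose $h_n$ in the family such that $h_n>\frac12$ on $\mathcal C$, and $h_n<\frac12$ at distance at least $1/n$ from $\mathcal C$. Then

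$$\nu_y(\mathcal C)=\lim_{n\to\infty}\nu_y(\{h_n>\tfrac12\})\in\mathbb Z.$$

By regularity, $\nu_y$ takes integer values on all Borel sets, and so does $|\nu_y|$. Every point of its support is then an atom of mass at least one. Thus $\nu_y$ is a finite sum of Dirac masses with integer coefficients. By Proposition 2.2, $T$ is an integral cycle.

**Area.** Since $T$ is rectifiable, $\tau$ is simple and $|T|=|\tau|\mu$. Therefore

$$\mathbf M(T)^2\le\mu(\mathbb R^d)\int|\tau|^2\,d\mu\le\int|\tau|^2\,d\mu.$$

If $T\ne0$, equality forces $\mu(\mathbb R^d)=1$ and $|\tau|$ constant $\mu$-almost everywhere. This proves the last assertion. ∎

### 5.2 Convergence of the action

**Theorem 5.2 ($\Gamma$-convergence).** *For every integral cycle $T$ in $\mathbb R^d$ there are Hermitian tuples $X^N$, defined for all $N$, such that*

$$T_{X^N}\to T,\qquad E_N(X^N)\to\mathbf M(T)^2.$$

*If $T$ is supported in $\mathbb T^d\subset\mathbb R^{2d}$, the same holds with unitary $d$-tuples.*

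*Together with Theorem 5.1, this shows that $E_N$ $\Gamma$-converges to the functional equal to $\mathbf M(T)^2$ on integral cycles and to $+\infty$ otherwise.*

*Proof.* The case $T=0$ is trivial, so we assume $T\neq0$.

**Polyhedral cycles.** By slicing with spheres, there are radii $R_n\to\infty$ such that the restriction $S_n$ of $T$ to $B_{R_n}$ is integral and $\mathbf M(\partial S_n)\to0$. Proposition 2.3 gives polyhedral chains $\Pi_n\to T$ with

$$\limsup\mathbf M(\Pi_n)\le\mathbf M(T),\qquad \mathbf M(\partial\Pi_n)\to0.$$

The boundary $\partial\Pi_n$ is a sum of closed polygons whose lengths add up to $\mathbf M(\partial\Pi_n)$. We subtract from $\Pi_n$ the cone over each polygon from one of its vertices. The total mass of these cones is at most $\mathbf M(\partial\Pi_n)^2$. We may thus assume that $\partial\Pi_n=0$. The supports lie in shrinking neighbourhoods of $\operatorname{spt}T$.

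**Smooth maps.** Triangulate $\Pi_n$, and take each oriented triangle as many times as its multiplicity. Since $\partial\Pi_n=0$, the edges can be matched in pairs with opposite orientations. Gluing them gives a closed oriented surface $\Sigma$ and a piecewise linear map $\varphi$ with $\varphi_\#[\Sigma]=\Pi_n$ and area $\mathbf M(\Pi_n)$.

This map is Lipschitz for a compatible smooth structure. We approximate it by smooth maps, uniformly and in $W^{1,2}$. The forms $d\varphi_j\wedge d\varphi_k$ then converge in $L^1$, so both the currents and the areas converge.

In the case of the torus we also compose with the nearest point retraction onto $\mathbb T^d$. It fixes $T$, and its Lipschitz constant on the shrinking neighbourhoods tends to one.

**The area form.** For a smooth map $\varphi$, let $\mathcal J\,dA$ be its area element with respect to some metric on $\Sigma$. Put

$$\Omega=Z^{-1}(\mathcal J^2+\varepsilon^2)^{1/2}\,dA,\qquad Z=\int_\Sigma(\mathcal J^2+\varepsilon^2)^{1/2}\,dA.$$

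The form $\Omega$ is smooth, and the action (1.1) is at most $Z^2$. As $\varepsilon\to0$, $Z$ tends to the area of $\varphi$.

**Quantization.** Set $X_j=Q_N(\varphi_j)$. These matrices are uniformly bounded. By (2.3),

$$F_{jk}=\frac1{2\pi N}Q_N(\{\varphi_j,\varphi_k\})+O(N^{-2}),\qquad p(X)=Q_N(p\circ\varphi)+O(N^{-1}) \tag{5.3}$$

in the operator norm, for every polynomial $p$. The trace asymptotics in Proposition 2.4 now show that $E_N(X)$ tends to (1.1), and that

$$T_X(p\,dx_j\wedge dx_k)\to\int_\Sigma p(\varphi)\,d\varphi_j\wedge d\varphi_k.$$

Thus $T_X\to\varphi_\#[\Sigma]$.

For a map into the torus, with components $z_j:\Sigma\to S^1$, put $A_j=Q_N(z_j)$. By (2.3),

$$A_j^*A_j=I+N^{-1}Q_N(c_j)+O(N^{-2})$$

for a smooth function $c_j$. For large $N$, the unitary matrix $U_j=A_j(A_j^*A_j)^{-1/2}$ therefore satisfies

$$U_j=Q_N(z_j)-\tfrac1{2N}Q_N(z_jc_j)+O(N^{-2}).$$

The second term changes commutators only by $O(N^{-2})$. Hence (5.3) holds for the real and imaginary parts of the $U_j$, and the same conclusion follows.

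A diagonal argument in the metric $\mathsf d$ gives $T_{X^N}\to T$ and $\limsup E_N(X^N)\le\mathbf M(T)^2$. The opposite inequality is (5.1). ∎

### 5.3 Convergence to minimal surfaces

The homology class of an integral cycle $T$ in $\mathbb T^d$ is given by its integer periods

$$m_{jk}(T)=\frac1{4\pi^2}T(d\theta_j\wedge d\theta_k).$$

For a unitary tuple with $\delta\le1$ we use the winding invariants of [12],

$$m_{jk}(U)=\frac i{2\pi}\operatorname{Tr}\log W_{jk}.$$

They are integers because $\det W_{jk}=1$. They depend continuously on $U$, and so they are locally constant.

**Lemma 5.3.** *Let unitary tuples $U^N$ of bounded action generate $(\mu,T)$. Then $\mu$ and $T$ are supported in $\mathbb T^d$, and $m(U^N)=m(T)$ for all large $N$.*

*Proof.* The tuples are uniformly bounded, so Lemma 3.2 applies to polynomials after a fixed cut-off. The function $|z_j|^2-1$ is mapped to the zero matrix. By (3.3), $\int(|z_j|^2-1)^2\,d\mu=0$. Hence $\mu$, and with it $T=\tau\mu$, is supported in $\mathbb T^d$.

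Since $\|W_{jk}-I\|_2\le\delta\to0$, we have

$$\operatorname{Tr}\log W_{jk}=\operatorname{Tr}(W_{jk}-I)+O(\delta^2)=\operatorname{Tr}\big([U_j,U_k]U_j^*U_k^*\big)+O(\delta^2).$$

By (3.3) and Definition 2.1,

$$-2\pi i\operatorname{Tr}\big([U_j,U_k]U_j^*U_k^*\big)=T_U(\bar z_j\bar z_k\,dz_j\wedge dz_k)+O(\delta^2).$$

The right-hand side tends to $-T(d\theta_j\wedge d\theta_k)$. Thus the integers $m_{jk}(U^N)$ converge to $m_{jk}(T)$. ∎

**Theorem 5.4 (Convergence to minimal surfaces).**

*(i) Let $m=(m_{jk})_{j<k}\ne0$ be a family of integers, and let $\mathcal A(m)$ be the least mass of an integral cycle in $\mathbb T^d$ with periods $m$. For all large $N$, the action (1.3) attains its minimum on*

$$\mathcal U_N(m)=\{U:\ \delta(U)\le1,\ m(U)=m\}.$$

*Every minimizer $U^N$ solves (1.4), and $E_N(U^N)\to\mathcal A(m)^2$. Every sequence of minimizers has a subsequence that generates $\big(|T|/\mathcal A(m),\,T\big)$, where $T$ is area minimizing in the class $m$.*

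*(ii) Let $\mathcal K$ be a non-empty set of integral cycles in $\mathbb T^d$, all of mass $\mathcal A$. Suppose that, for some $\varepsilon>0$, every integral cycle $T\notin\mathcal K$ in $\mathbb T^d$ with $\mathsf d(T,\mathcal K)\le\varepsilon$ has mass greater than $\mathcal A$. Then for all large $N$ there are local minimizers $U^N$ of (1.3) with*

$$E_N(U^N)\to\mathcal A^2,\qquad \mathsf d(T_{U^N},\mathcal K)\to0.$$

*Proof.* (i) Let $S$ be any integral cycle with periods $m$; a sum of coordinate tori is an example. By Lemma 5.3, the unitary tuples that Theorem 5.2 associates with $S$ belong to $\mathcal U_N(m)$ for large $N$. This set is compact, so minimizers $U^N$ exist. Taking the infimum over $S$, we get

$$\limsup E_N(U^N)\le\mathcal A(m)^2.$$

In particular $\delta(U^N)\to0$. Since $m(U)$ is locally constant, $U^N$ is an interior point of $\mathcal U_N(m)$ for large $N$. It therefore solves (1.4).

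By Theorem 5.1 and Lemma 5.3, every subsequence has a further subsequence generating a pair $(\mu,T)$, where $T$ is an integral cycle in $\mathbb T^d$ with periods $m$. Along it,

$$\mathcal A(m)^2\le\mathbf M(T)^2\le\liminf E_N(U^N)\le\limsup E_N(U^N)\le\mathcal A(m)^2.$$

All the inequalities are equalities. The last assertion of Theorem 5.1 identifies $\mu$.

(ii) We follow the argument of Kohn and Sternberg [22]. Let $U^N$ minimize $E_N$ on the compact set $\{U:\mathsf d(T_U,\mathcal K)\le\varepsilon\}$. By Theorem 5.2 this set is non-empty for large $N$, and $\limsup E_N(U^N)\le\mathcal A^2$.

By Theorem 5.1 and Lemma 5.3, every limit $T$ is an integral cycle in $\mathbb T^d$ with $\mathsf d(T,\mathcal K)\le\varepsilon$ and $\mathbf M(T)\le\mathcal A$. Hence $T\in\mathcal K$. It follows that $\mathsf d(T_{U^N},\mathcal K)\to0$ and $E_N(U^N)\to\mathcal A^2$. For large $N$ the constraint is inactive, so $U^N$ is a local minimizer. ∎

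The limits in (i) are classical branched minimal surfaces, possibly with multiplicity, by the regularity theory of two-dimensional area minimizing currents [9, 10].

**Remark 5.5.** For $d=4$ the limit is explicit. In a suitable orthonormal basis, $m=\lambda_1e_1\wedge e_2+\lambda_2e_3\wedge e_4$ with $\lambda_1,\lambda_2\ge0$. If $\lambda_1\lambda_2>0$, the dual class is a positive integral $(1,1)$-class for the complex structure determined by this basis. It is then represented by a holomorphic curve, which minimizes area by Wirtinger's inequality. If $\lambda_1\lambda_2=0$, the class is represented by a flat torus with multiplicity. In both cases $\mathcal A(m)=4\pi^2(\lambda_1+\lambda_2)$, and so

$$\lim_{N\to\infty}\ N\min_{\mathcal U_N(m)}\sum_{j<k}\|[U_j,U_k]\|_2^2=4\pi^2\big(|m|^2+2|\operatorname{Pf}m|\big).$$

For example, take $m_{12}=m_{13}=m_{34}=1$ and all other entries zero. Then $\mathcal A(m)=4\pi^2\sqrt5$. The area of a flat subtorus is $4\pi^2\sqrt p$ for a positive integer $p$, and $\sqrt5$ is not a sum of two or more such square roots. A single flat torus has Pfaffian zero. Hence the limit surface in this class is not a union of flat tori.

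### 5.4 Convergence to the round sphere

For $d=3$ the enclosed volume is represented by

$$V(X)=-2\pi i\operatorname{Tr}\big(X_1[X_2,X_3]\big).$$

This is the cubic term of the Myers model [24].

**Theorem 5.6 (Isoperimetric inequality).** *Let $X^N$ be Hermitian triples with $\sup_N\|X^N\|<\infty$ and $V(X^N)\to4\pi/3$. Then*

$$\liminf_{N\to\infty}E_N(X^N)\ge16\pi^2.$$

*If $E_N(X^N)\to16\pi^2$, then every generated pair consists of a sphere of radius one, with multiplicity one, and its normalized area measure.*

*Proof.* We may assume that the action is bounded and that the sequence generates $(\mu,T)$. The integral cycle $T$ has compact support. It is therefore the boundary of a compactly supported, integer valued function $\Theta\in BV(\mathbb R^3)$, whose total variation is $\mathbf M(T)$.

Since $V(X)=T_X(x_1\,dx_2\wedge dx_3)$, integrality and the sharp Sobolev inequality give

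$$\frac{4\pi}3=\int\Theta\le\int|\Theta|^{3/2}\le\frac{\mathbf M(T)^{3/2}}{6\sqrt\pi}.$$

Thus $\mathbf M(T)\ge4\pi$, and (5.1) proves the inequality. In the case of equality, $\Theta$ takes only the values $0$ and $1$ and is the indicator function of an isoperimetric set, that is, of a unit ball. Theorem 5.1 then identifies $\mu$. ∎

The bound is attained by the fuzzy spheres $X_j=2L_j/N$, where $L_j$ are the spin matrices of dimension $N$. Integrality is essential here. For $R>1$, the real cycle bounding $R^{-3}\mathbf 1_{B_R}$ encloses the same volume and has mass $4\pi/R$.

## 6 Conclusions

We have identified the variational limit of the matrix regularization of the area. The action bound gives the approximate product and chain rules (3.3) and (3.4), together with their averaged forms in Lemma 3.4. Combined with the index inequality (3.9), these show that the winding numbers of the matrix current are almost integers. Consequently, every sequence of bounded action subconverges to an integral cycle, and the $\Gamma$-limit of the action is the squared area.

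As far as we know, this is the first compactness and $\Gamma$-convergence theorem for the matrix action. It yields exact solutions of (1.4) in every topological sector for large $N$. Along subsequences they converge to area minimizing surfaces, over which their eigenvalues equidistribute.

Three questions are not answered here. Our existence result covers minimizing and locally minimizing surfaces, but not unstable ones. When a homology class contains several minimizers, we do not determine which of them are selected. Finally, Theorem 5.6, unlike Theorem 5.1, assumes a bound on the operator norms.
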